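\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainlem}{Main Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}
\newcommand{\EC}{\widehat{\mathbb C}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BH}{\mathbb H}
\newcommand{\MS}{\mathcal S}
\newcommand{\MT}{\mathcal T}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Local connectivity of Julia sets with Siegel disks beyond bounded type}
\author{Claude}
\date{Autonomous unpublished manuscript}

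\begin{abstract}
We prove that a connected rational Julia set is locally connected if each recurrent critical point in it lies on the boundary of a Siegel disk which either has bounded type, or is a quadratic-like Jordan disk with arbitrary rotation number. In particular, the Julia set of $e^{2\pi i\theta}z+z^2$ with $\theta$ irrational is locally connected exactly when there is a Siegel disk bounded by a Jordan curve through the critical point. For $\theta$ of high type this is Herman's condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Proofs that a Julia set is locally connected rest on the shrinking of small sets under pullback. For geometrically finite maps this comes from an expanding metric \cite{TY96}. In the absence of recurrent critical points it comes from a theorem of Ma\~n\'e \cite{Man93}; see \cite{CJY94}. Neither applies on the boundary of a Siegel disk.

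Let $P_\theta(z)=e^{2\pi i\theta}z+z^2$, where $\theta=[0;a_1,a_2,\dots]$ is irrational. Petersen \cite{Pet96} proved that $J(P_\theta)$ is locally connected when $\theta$ has bounded type, and Yampolsky \cite{Yam99} gave a second proof. Petersen and Zakeri \cite{PZ04} extended this to $\log a_n=O(\sqrt n)$, and Shen \cite{She18} enlarged their class slightly. For polynomials of higher degree with bounded type Siegel disks, J.~Yang \cite{Yan20} proved local connectivity along the Siegel boundary, and Drach and Yang \cite{DY25} proved it everywhere for non-renormalizable maps.

For rational maps, Wang, Yang, Zhang and Zhang \cite{WYZZ} proved that a connected Julia set with Siegel disks is locally connected if every critical orbit is finite, is attracted to an attracting cycle, or meets the closure of a bounded type Siegel disk. Fu and Yang \cite{FY23} allowed parabolic basins as well. Both theorems require bounded type. They also require every infinite critical orbit in the Julia set to land on a Siegel boundary.

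\subsection{Main results}

We weaken both requirements.

\begin{defi}
A cycle of Siegel disks of period $p$ is \emph{tame} if it contains a disk $\Delta$ satisfying one of the following:
\begin{enumerate}
\item[(a)] The rotation number of $f^p$ on $\Delta$ has bounded type; or
\item[(b)] $\partial\Delta$ is a Jordan curve, and $f^p$ has a quadratic-like restriction whose domain contains $\overline\Delta$ and whose critical point lies on $\partial\Delta$.
\end{enumerate}
\end{defi}

No arithmetic condition is imposed in (b).

\begin{mainthm}
Let $f$ be a rational map of degree at least two with connected Julia set. Suppose that every recurrent critical point in $J(f)$ lies on the boundary of a Siegel disk belonging to a tame cycle. Then $J(f)$ is locally connected.
\end{mainthm}

A recurrent point whose orbit meets the closure of a cycle of Siegel disks lies in that closure. Hence case (a) contains the theorems of \cite{WYZZ} and \cite{FY23}. It also allows arbitrary non-recurrent critical orbits, which may accumulate on Siegel boundaries and on parabolic points. Case (b) gives a necessary and sufficient condition in the quadratic family.

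\begin{cor}\label{cor:quad}
For irrational $\theta$, the set $J(P_\theta)$ is locally connected if and only if $P_\theta$ has a Siegel disk bounded by a Jordan curve through the critical point. There is $N_0$ such that, if $a_n\ge N_0$ for all $n$, then $J(P_\theta)$ is locally connected if and only if $\theta$ is a Herman number.
\end{cor}

The second statement uses the results of Cheraghi \cite{Che17} and Shishikura and Yang \cite{SY16}. It covers all Diophantine numbers of high type, such as $a_n=2^nN_0$, and some Liouville numbers. The geometric condition in the first statement is conjectured to be equivalent to Herman's condition for every $\theta$ (see \cite[\S1.2]{DLZ26}). We do not prove that conjecture.

The Main Theorem is deduced from a local statement, in which nothing is assumed about critical points off $\partial\Delta$.

\begin{mainlem}
Let $f$ be a rational map of degree at least two with a fixed Siegel disk $\Delta$ satisfying \textup{(a)} or \textup{(b)}. There are $\eta>0$ and $\varepsilon_N\to0$ with the following property. Suppose $V$ is connected and, for $0\le t\le N$, the set $f^t(V)$ misses $\overline\Delta$, has diameter at most $\eta$, and lies within distance $\eta$ of $\partial\Delta$. Then $\diam V\le\varepsilon_N$.
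\end{mainlem}

Case (b) relies on the bounds of Dudko and Lyubich \cite{DL22} and of Dudko and Lim \cite{DLim26}. These are cited as preprints and stated in Theorem \ref{thm:DL}. Case (a) is independent of them.

\subsection{Sketch of the proofs}

We uniformize the outside of $\Delta$ by a half-plane. As Petersen observed \cite[Lemma 1.11]{Pet96}, an inverse branch contracts the hyperbolic metric definitely near an interval which it moves off the boundary. This principle also underlies \cite{WYZZ}.

For bounded type (Section \ref{sec:bdd}) we show that a backward orbit can move away from $\partial\Delta$ only at the cost of a proportional amount of contraction. The resulting bound on derivatives is integrable up to the boundary. The other critical values produce summable errors, as in the approximate Schwarz lemma of de Faria and de Melo \cite{dFdM00}.

For unbounded type (Section \ref{sec:quad}) a backward orbit can stay for a very long time near an almost parabolic point, and this argument fails. The bounds of \cite{DLim26} control each preimage of $\Delta$, but a small set may follow a long chain of such preimages. We use a symbolic version of Petersen's nest of puzzle pieces and prove that it stays at bounded hyperbolic distance from one preimage of $\Delta$ and one half-disk. A first entry argument, as in \cite{Pet96,Yam99}, then gives the Main Lemma. Related complex bounds are obtained in \cite{DLL26} for the purpose of rigidity.

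In Section \ref{sec:main} we combine the Main Lemma with Ma\~n\'e's theorem. As in \cite{TY96,WYZZ}, we conclude with Whyburn's criterion.

\medskip
\noindent\textbf{Notations.} The upper half-plane is $\BH$, and $|I|$ is the length of an interval. For a holomorphic map $g$ between subsets of $\BH$, its hyperbolic derivative is $\|Dg(z)\|=|g'(z)|\im z/\im g(z)$. The hyperbolic $D$-neighborhood of $X\cap\BH$ is $N_D(X)$. Diameters are Euclidean in $\BH$ and spherical in $\EC$ unless called hyperbolic. Constants in $\lesssim$ and $\asymp$ may depend on $f$.

\section{External coordinates}\label{sec:tools}

Let $\Delta$ be a fixed Siegel disk whose boundary $\Gamma$ is a Jordan curve. Then $f|_{\overline\Delta}$ is conjugate to a rotation. Let $\sigma$ be the invariant probability measure on $\Gamma$. Choose a Riemann map $\phi$ from the unit disk onto $\Omega=\EC\setminus\overline\Delta$, and put $\pi(z)=\phi(e^{2\pi iz})$. Then $\pi:\BH\to\Omega\setminus\{\phi(0)\}$ is a universal covering. It extends continuously to a covering $\R\to\Gamma$, and we lift $\sigma$ to $\R$.

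Let $\omega(z,I)$ be the harmonic measure of an interval $I$ at $z\in\BH$, and put
\[
H_\kappa(I)=\{z\in\BH:\omega(z,I)>\kappa\}.
\]
This is a lens of diameter $\lesssim|I|/\kappa$. The lens $H_{1/2}(I)$ is the half-disk on $I$, and $N_D(H_{1/2}(I))=H_{\kappa}(I)$ with $\kappa=\kappa(D)$.

\begin{lem}\label{lem:loewner}
Let $g$ be holomorphic with values in $\BH$, and suppose it extends continuously to a homeomorphism from $I$ onto a real interval.
\begin{enumerate}
\item If $g$ is defined on $\BH$, then $\omega(g(z),g(I))\ge\omega(z,I)$.
\item If $g$ is defined on the half-disk of radius $r_0$ about the midpoint of $I$, and $|I|/\kappa$ is small compared with $r_0$, then for $z\in H_\kappa(I)$,
\[
\omega(g(z),g(I))\ge\omega(z,I)-C(r_0)|I|^2/\kappa .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By the maximum principle, $\omega(g(z),g(I))$ is at least the harmonic measure of $I$ in the domain of $g$. This gives (1). For (2), put the midpoint at $0$. The harmonic measure of $I$ in the half-disk is $\omega(z,I)-\omega(r_0^2/\bar z,I)$. The last term is $\lesssim|I|\im z/r_0^2$, and $\im z\lesssim|I|/\kappa$.
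\end{proof}

The Schwarz lemma, applied to a punctured half-plane, gives the following.

\begin{lem}\label{lem:omit}
If a holomorphic map $g:\BH\to\BH$ omits a point within hyperbolic distance $D$ of $g(z)$, then $\|Dg(z)\|\le\lambda(D)<1$.
\end{lem}

We will also use that, for fixed $n$, a connected set is uniformly small if its image under $f^n$ is small. We refer to this as \emph{continuity}.

\section{Proof of the Main Lemma: bounded type}\label{sec:bdd}

Assume (a), and normalize so that $\Gamma\subset\C$. By Zhang's theorem \cite{Zha11}, $\Gamma$ is a quasicircle containing a critical point. So $\phi$ and the linearizing map extend quasiconformally, and $\sigma$ is a doubling measure both on $\Gamma$ and on $\R$. For $z=x+iy$ put
\[
s(z)=\sigma([x-y,x+y]).
\]
There is $a>0$ such that
\begin{equation}\label{eq:holder}
s(z)\lesssim y^a\quad\text{and}\quad y\lesssim s(z)^a\qquad(y\le1).
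\end{equation}

Fix $r_0$ so small that half-disks of radius $r_0$ centered on $\R$ project to sets which contain no critical value and have small preimage components. Let $S=\{0<\im z<y_0\}$, where $y_0\ll r_0$ is chosen below. A \emph{backward orbit} is a sequence $z_0,\dots,z_n$ in $S$ with $f(\pi(z_{t+1}))=\pi(z_t)$. Let $F_t$ be the lifted branch of $f^{-1}$ with $F_t(z_t)=z_{t+1}$. On any of these half-disks containing $z_t$, it is univalent, takes values in $\BH$, and is continuous up to $\R$. Put $G_t=F_{t-1}\circ\cdots\circ F_0$.

\subsection{Contraction along a block}

\begin{lem}\label{lem:onestep}
There is $b>0$ such that $s(z_{t+1})\lesssim\big(1+\|DF_t(z_t)\|^{-1}\big)^b s(z_t)$.
\end{lem}

\begin{proof}
Let $w=\pi(z_{t+1})$ and $r(\cdot)=\dist(\cdot,\Gamma)$. Since $\pi$ is locally quasisymmetric, $s(z_{t+1})$ is comparable to the $\sigma$-measure of the disk $U$ of radius $2r(w)$ about $w$. The analogous statement holds for $z_t$. Every critical point is at distance at least $r(w)$ from $w$, so $|f'|\lesssim|f'(w)|$ on $U$. Hence $f(U)$ lies in a disk about $f(w)$ of radius
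\[
\lesssim|f'(w)|\,r(w)\asymp\|DF_t(z_t)\|^{-1}\,r(f(w)).
\]
The claim follows because $\sigma$ is invariant and doubling.
\end{proof}

Write $z_0=x+iy$ and $I_0=[x-y,x+y]$. Put $I_{t+1}=F_t(I_t)$ as long as this set is real. Let $m$ be the first index with $F_m(I_m)\not\subset\R$, and let $m=n$ if there is none.

\begin{lem}\label{lem:block}
If $y_0$ is small, then $m\lesssim1/s(z_0)$, $\|DG_m(z_0)\|\le2$ and $s(z_m)\asymp s(z_0)$. Moreover, there are $\lambda<1$ and $b_1>0$ such that, if $m<n$, the number $\mu=\|DG_{m+1}(z_0)\|$ satisfies
\[
\mu\le\lambda\quad\text{and}\quad s(z_{m+1})\le\mu^{-b_1}s(z_0).
\]
\end{lem}

\begin{proof}
For $t<m$, the interior of $\pi(I_t)$ does not contain the image of a critical point on $\Gamma$. Since the rotation number has bounded type, $m\lesssim1/\sigma(I_0)$ and the arcs $\pi(I_t)$ have bounded overlap. Thus
\[
\sum_{t\le m}|I_t|^2\lesssim\max_t|I_t|,
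\]
which tends to $0$ with $y_0$.

Fix $\kappa\le1/4$. If $y_0$ is small in terms of $\kappa$, then Lemma \ref{lem:loewner}(2) shows inductively that $G_t$ is defined on $H_\kappa(I_0)$ and maps it into $H_{\kappa/2}(I_t)$ for $t\le m$. It also gives $\omega(z_m,I_m)\ge1/4$. By the Schwarz lemma on $H_\kappa(I_0)$,
\begin{equation}\label{eq:almost}
\|DG_m(z_0)\|\le1+o(1)\quad\text{as }\kappa\to0 .
\end{equation}

The map $G_m$ extends univalently by reflection. By Koebe's theorem, $|G_m'(z_0)|$ is comparable to $|G_m'|$ on the middle half of $I_0$. That half carries a definite share of $\sigma(I_0)$, so its image has length $\asymp|I_m|$. The one-quarter theorem now gives $\im z_m\gtrsim|I_m|$. Therefore $z_m$ is at bounded hyperbolic distance from the top of the half-disk on $I_m$, and $s(z_m)\asymp s(z_0)$. These bounds do not depend on $\kappa$.

Suppose $m<n$. Near a non-critical point of $\Gamma$, the map $f$ is a homeomorphism preserving $\Gamma$. So $w=\pi(z_{m+1})$ is close to a critical point $c\in\Gamma$, of local degree $d\ge2$. Straighten $\Gamma$ near $f(c)$ by a quasiconformal chart, and lift this chart by $f$. In these charts $f(u)=u^d$, the disk $\Delta$ is the lower half-plane near $f(c)$, and it is the sector $-\pi/d<\arg u<0$ near $c$.

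If $w$ made a very small angle with a side of this sector, then $f(w)$ would make a very small angle with a real half-axis, which the branch maps into $\Gamma$. The position of $z_m$ over $I_m$ would force $I_m$ to lie in that half-axis, contrary to the choice of $m$. So $w$ makes a definite angle with $\Delta$. It is then at bounded hyperbolic distance from the ray $\arg u=\pi/d$, which lies in $\Omega$ and is omitted by the branch.

At $z_m$, the hyperbolic metric of the half-disk of radius $r_0$ about the midpoint of $I_m$ is asymptotic to that of $\BH$ as $y_0\to0$. Hence Lemma \ref{lem:omit} gives $\|DF_m(z_m)\|\le\lambda_0<1$, with $\lambda_0$ independent of $\kappa$ and of small $y_0$. Choosing first $\kappa$ and then $y_0$, we get $\mu\le\lambda<1$ from \eqref{eq:almost}. Finally $\|DF_m(z_m)\|\ge\mu/2$, so Lemma \ref{lem:onestep} gives $s(z_{m+1})\le C\mu^{-b}s(z_0)$. As $\mu\le\lambda$, the constant is absorbed by increasing the exponent.
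\end{proof}

\subsection{An integrable bound for the derivative}

\begin{prop}\label{prop:deriv}
There are $C,\alpha>0$ and $\tau_n\to0$ such that every backward orbit satisfies
\[
y\,|G_n'(z_0)|\le\min\{Cy^\alpha,\tau_n\},\qquad y=\im z_0 .
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:block} repeatedly. This divides the orbit into $j$ complete blocks and a remainder. With $\beta=\min\{1/b_1,a\}$, multiplication gives
\[
\|DG_n(z_0)\|\lesssim\min\big\{\lambda^j,\ (s(z_0)/s(z_n))^\beta\big\}.
\]
By \eqref{eq:holder},
\[
y|G_n'(z_0)|=\|DG_n(z_0)\|\im z_n\lesssim s(z_0)^\beta\lesssim y^{a\beta}.
\]
Apply this estimate to $z_t,\dots,z_n$ and use $\|DG_t(z_0)\|\lesssim1$. We get $y|G_n'(z_0)|\lesssim s(z_t)^\beta$ for every $t$. If some $s(z_t)\le n^{-1/2}$, this is $\lesssim n^{-\beta/2}$. Otherwise every block has length $\lesssim n^{1/2}$, so $j+1\gtrsim n^{1/2}$ and $\lambda^j$ is small.
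\end{proof}

\begin{proof}[Proof of the Main Lemma in case \textup{(a)}]
A lift of $f^N(V)$ lies in a box $Q=[x-\delta,x+\delta]\times(0,\delta]$, where $\delta\to0$ as $\eta\to0$. Suppose the first $t$ inverse branches along the orbit of $V$ are defined on $Q$, with images in $S$. Join any two points of $Q$ by vertical segments and the top side. Proposition \ref{prop:deriv} gives
\begin{equation}\label{eq:box}
\diam G_t(Q)\le2\int_0^\delta\min\{Cy^\alpha,\tau_t\}\frac{dy}{y}+2\min\{C\delta^\alpha,\tau_t\}\lesssim\delta^\alpha .
\end{equation}
The set $G_t(Q)$ contains a lift of $f^{N-t}(V)$. So if $\eta$ is small and $t<N$, the next branch is defined on it. By continuity the next image is small, and it contains a lift of $f^{N-t-1}(V)$, so it lies in $S$. Thus \eqref{eq:box} holds for $t=N$. Its middle expression tends to $0$ as $N\to\infty$ by dominated convergence.
\end{proof}

\section{Proof of the Main Lemma: arbitrary rotation numbers}\label{sec:quad}

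The Main Lemma is invariant under topological conjugacy near $\overline\Delta$. By the straightening theorem \cite{DH85}, we may assume in case (b) that $f=P=P_\theta$ and that the Jordan curve $\Gamma$ contains the critical point $c$. We normalize by $\phi(0)=\infty$ and $\pi(0)=c$.

Put $c_n=(P|_\Gamma)^n(c)$ for $n\in\Z$. Let $q_k$ be the denominators of the convergents of $\theta$, and $\ell_k=\dist(q_k\theta,\Z)$. An arc or interval of $\sigma$-measure $\ell_k$ is said to have \emph{level} $k$. We recall three facts about rotations, valid for large $k$:
\begin{itemize}
\item $\dist(n\theta,\Z)\ge\ell_k$ for $0<n<q_{k+1}$.
\item The points $c_{q_k}$ alternate between the two sides of $c$.
\item The points $c_{q_{k-1}+mq_k}$, $0\le m\le a_{k+1}$, are consecutive closest approaches of the forward orbit to $c$ from one side.
\end{itemize}

\subsection{Bounds for bubbles}

We have $P^{-1}(\overline\Delta)=\overline\Delta\cup B_0$, where $B_0$ is a closed Jordan disk and $B_0\cap\overline\Delta=\{c\}$. A \emph{bubble} of generation $n$ is a component of $P^{-n}(B_0)$. Its \emph{root} is its point mapped to $c$ by $P^n$. Let $B_n$ be the bubble rooted at $c_{-n}$. The remaining bubbles miss $\overline\Delta$.

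\begin{thm}[Dudko--Lyubich, Dudko--Lim]\label{thm:DL}
There is a universal $K$ such that the following hold for every $\theta$ of bounded type, with the hyperbolic metric of $\C\setminus\overline\Delta$.
\begin{enumerate}
\item Let $I^-,I,I^+$ be consecutive arcs of level $k$. The curves in $\Omega$ joining $I$ to $\Gamma\setminus(I^-\cup I\cup I^+)$ have extremal width at most $K$.
\item If $q_k\le n<q_{k+1}$, then the Euclidean diameter of $B_n$ is at most $K|c_{-n}-c_{q_k-n}|$. Moreover, $B_n\setminus\{c_{-n}\}$ lies within hyperbolic distance $K$ of the geodesic from $\infty$ to $c_{-n}$.
\item Every bubble not rooted on $\Gamma$ has hyperbolic diameter at most $K$.
\end{enumerate}
Furthermore, for every irrational $\theta$ there is a unique full continuum containing $0$ and $c$ which $P_\theta$ maps homeomorphically onto itself. It is the Hausdorff limit of the closed Siegel disks for a sequence of bounded type numbers $\theta_m\to\theta$.
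\end{thm}

Part (1) is from \cite{DL22}, in the form \cite[Theorem 2.1]{DLim26}. Parts (2) and (3) are contained in \cite[Theorem A]{DLim26}. The continuum in the last statement is the Mother Hedgehog of \cite{DL22}; see also \cite[\S1.3.2]{DLim26} and \cite[\S1.2]{DLZ26}.

\begin{lem}\label{lem:limit}
Statements \textup{(2)} and \textup{(3)} hold for our $\theta$. In addition, for all large $k$, adjacent or overlapping intervals of level $k$ in $\R$ have uniformly comparable lengths.
\end{lem}

\begin{proof}
By uniqueness, the Mother Hedgehog is $\overline\Delta$. So the closed Siegel disks of $P_{\theta_m}$ converge to $\overline\Delta$. The normalized exterior Riemann maps and the hyperbolic metrics then converge locally uniformly.

Any limit of $c_{-n}(\theta_m)$ lies in $\overline\Delta$ and is mapped to $c$ by $P^n$, so it equals $c_{-n}$. Each bubble is the image of $B_0$ under a branch of $P^{-n}$ that is univalent near $B_0$. It is therefore the Hausdorff limit of bubbles of $P_{\theta_m}$. Those are rooted on the Siegel boundary for large $m$ exactly when the limit is. This gives (3) and the diameter bound in (2).

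The set $B_n\setminus\{c_{-n}\}$ lies within distance $K$ of any limit of the geodesics in (2). Since it accumulates at $c_{-n}$, the limit geodesic ends at $c_{-n}$. This proves (2). It also shows that the arguments of the points $c_{-n}(\theta_m)$, in the exterior Riemann coordinates, converge to that of $c_{-n}$.

For short arcs, (1) says that $|I^\pm|\gtrsim|I|$ in these coordinates. This passes to the limit for arcs with endpoints among the $c_{-n}$, and then to all arcs by density. Of two overlapping intervals of level $k$, each lies in the union of the other and a neighbor of the other.
\end{proof}

Since $P^{q_k}\to\mathrm{id}$ uniformly on $\Gamma$, we obtain $\diam B_n\to0$. So for large $n$ each lift of $B_n$ is small and, by (2), lies in a cone
\begin{equation}\label{eq:cone}
\{z:|\re z-x|\le K'\im z\}
\end{equation}
at its root $x$, with $K'$ independent of $n$.

\subsection{Contraction of inverse branches}

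Let $B$ be the lift of $B_0$ rooted at $0$, and let $v\in(0,1)$ be the lift of $c_1$. A \emph{branch} is a holomorphic map $F:\BH\to\BH$ with $P\circ\pi\circ F=\pi$. It is a conformal map onto $\BH\setminus(B+\Z)$, it satisfies $F(z+2)=F(z)+1$, and it extends continuously to $\R$. It sends the components of $\R\setminus(v+\Z)$ alternately onto intervals $(j,j+1)$ and into curves $\partial B+j$.

Thus a branch does one of three things to an open interval $I$. It is \emph{real} on $I$; or it \emph{raises} $I$ into a translate of $\partial B$; or it \emph{cuts} $I$, when $I$ meets $v+\Z$. A composition of branches raises (or cuts) $I$ if its first factor that is not real on the current image of $I$ does so.

Near $0$, a branch that is real there maps $B$ conformally onto part of a lift of $B_1$. So, after enlarging $K'$, the set $B$ also lies in the cone \eqref{eq:cone} at $0$. Since $B$ is connected, every point of bounded height in any fixed cone at $0$ is at bounded hyperbolic distance from $B$.

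\begin{lem}\label{lem:raise}
Suppose a composition $g$ of branches raises $I$, and $\omega(z,I)\ge\kappa$. Then, just after the raising step, the image of $z$ lies in $N_{C(\kappa)}(B+j)$ for the corresponding $j$. Moreover, $\|Dg(z)\|\le\lambda(\kappa)<1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:loewner}(1) and the Schwarz lemma, we may assume that $g$ is a single branch and $j=0$. On $B\setminus\{0\}$, both $\omega(\cdot,(-1,0))$ and $\omega(\cdot,(0,1))$ exceed some $\kappa_0>0$. By the maximum principle, both are at least $\kappa_0\kappa$ at $g(z)$. So $g(z)$ lies in a bounded part of a cone at $0$. Now apply Lemma \ref{lem:omit}.
\end{proof}

\begin{lem}\label{lem:small}
Fix $D,h,\kappa>0$, and let $g$ range over compositions of $n$ branches.
\begin{enumerate}
\item $\diam\pi g(N_D(\{\zeta\}))\to0$ as $n\to\infty$, uniformly in $g$ and in $\im\zeta\le h$.
\item $\diam\pi g(N_D(B))\to0$ as $n\to\infty$, uniformly in $g$.
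\item $\diam\pi g(H_\kappa(I))\to0$ as $\sigma(I)\to0$, uniformly over all $n$ and all $g$ that do not cut $I$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Precompose $\pi g$ with an automorphism of $\BH$ taking $i$ to $\zeta$. The Green function of $P$ along these maps is $O(2^{-n})$ on compact sets. So the maps form a normal family, and every limit takes values in the filled Julia set. The image of a nonconstant limit would be open, and would therefore meet some $P^{-m}(\Delta)$. But $\pi g$ omits that set for $n\ge m$.

(2) By (1), it suffices to show that bubbles of large generation are small. Given a bubble, let $m$ be the first time that its image is some $B_j$. If $m$ is bounded, then $j$ is large and continuity applies. If $m$ is large, consider the image at time $m-1$. Its lifts have bounded hyperbolic diameter in $\BH$. For large $j$ this follows from Theorem \ref{thm:DL}(3), since the lifts have Euclidean diameter less than $1/2$. The other $j$ give finitely many compact subsets of $\BH$, up to translation. Now apply (1).

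(3) While the branches are real on $I$, the image of $H_\kappa(I)$ stays in the lens over an interval of the same $\sigma$-measure, so it is small. If $I$ is raised, the image at that step is still small, and it lies in $N_C(B+j)$. If many steps remain, use (2). Otherwise use continuity.
\end{proof}

From now on $k$ is large, and $c_{\pm q_k}$ and nearby orbit points also denote their lifts near $0$. Let $g_k$ be the composition of $q_{k+1}$ branches that carries $0$ along the real backward orbit of $c$, with $g_k(0)=c_{-q_{k+1}}$. It is real on the interval $T_k$ between $c_{q_k}$ and $c_{q_{k+1}}$. It shifts $T_k$ by $\sigma$-distance $\ell_{k+1}$, and $g_k(c_{q_{k+1}})=0$.

\begin{lem}\label{lem:real}
The two intervals of level $k+1$ at the ends of $T_k$ have length $\asymp|T_k|$. In particular $|c_{q_{k+1}}|\asymp|c_{q_k}|$.
\end{lem}

\begin{proof}
Let $e=c_n$ be an endpoint of $T_k$, so that $n\in\{q_k,q_{k+1}\}$. Let $L$ be the open interval of level $k$ adjacent to $T_k$ at $e$. It contains no lift of $c_m$ with $1\le m<n$, so the $n$-th factor of $g_k$ raises it. By Lemma \ref{lem:limit}, $|L|\asymp|T_k|$.

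Let $I_1,I_2,\dots$ be the consecutive intervals of level $k+1$ going from $e$ into $T_k$. Put $t=|T_k|/|I_1|$, $\zeta_1=e+i|I_1|$ and $\zeta_2=e+i|T_k|$. Lemma \ref{lem:raise} applies along the segment $[\zeta_1,\zeta_2]$. So the hyperbolic distance between $g_k(\zeta_1)$ and $g_k(\zeta_2)$ is at most $\lambda\log t$, with $\lambda<1$ fixed.

Suppose $t$ is large. Let $m$ be maximal with $|I_1|+\dots+|I_m|\le|T_k|/2$, and let $T'$ be the rest of $T_k$. Consecutive $I_j$ are comparable, and $g_k$ shifts them by one place. Hence $g_k(T')$ is at distance $\gtrsim|T_k|$ from $e$, while $g_k(I_1)$ is within $C|I_1|$ of $e$. By Lemma \ref{lem:loewner}(1), $|g_k(\zeta_1)-e|\lesssim|I_1|$ and $\omega(g_k(\zeta_2),g_k(T'))\gtrsim1$. The first estimate gives $\omega(g_k(\zeta_1),g_k(T'))\lesssim1/t$. Harnack's inequality now yields $\log t-C\le\lambda\log t$, so $t$ is bounded.

For the last claim, use also $|c_{q_{k+1}}|\le|c_{-q_k}|\asymp|c_{q_k}|$.
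\end{proof}

\subsection{Itineraries and the critical nest}

Fix a small $h_0$, less than the height of $B$. Let $R$ be the component of $\{0<\im z<h_0\}\setminus(B+\Z)$ adjacent to $(0,1)$. Its integer translates are disjoint, and
\begin{equation}\label{eq:R}
R\subset\{z:-K'\im z\le\re z\le1+K'\im z\}.
\end{equation}
Let $F_0$ be the branch mapping $(v,v+1)$ onto $(0,1)$, and put $F_1(z)=F_0(z+1)$. Then $F_0$ maps $(v,1)$ into $(0,1)$ and raises $(0,v)$ into $\partial B$. Likewise $F_1$ maps $(0,v)$ into $(0,1)$ and raises $(v,1)$ into $\partial B+1$.

Since $F_0$ is continuous up to $\R$, every point of $\BH\setminus(B+\Z)$ close enough to $\R$ lies in a translate of $R$. Let $V$ be as in the Main Lemma, with $\eta$ small. For $t<N$, the set $P^t(V)$ then has a unique lift $V_t\subset R$. The connected set $F_0^{-1}(V_t)$ is close to $[v,v+1]$. So for $t<N-1$ it lies in $R$ or in $R+1$, and
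\[
V_t=F_{w_t}(V_{t+1})\quad\text{for some }w_t\in\{0,1\}.
\]
Points of $(0,1)$ have itineraries defined in the same way. The sets of such points sharing a word of length $n$ are the lifts of the components of $\Gamma\setminus\{c_0,\dots,c_{-n}\}$.

Let $J_k$ be the short open arc between $c$ and $c_{-q_k}$, and put $n_k=q_0+\dots+q_k$. By induction, $q_k\le n_k<q_k+q_{k+1}$. So $J_k$ is one of the components above for $n=n_k$. We say that $V_t$, and each of its points, has \emph{type} $k$ if $w_t\dots w_{t+n_k-1}$ is defined and is the word of $J_k$. When speaking of type $k$, we translate $V_t$ and the lift of $J_k$ by $-1$ if necessary, so that $0$ is an endpoint of $J_k$.

We have $J_k\subset J_{k-2}$. Also $P^{q_{k+1}}(J_{k+1})$ is the subarc of $J_k$ between $c$ and $c_{q_{k+1}}$. This gives two properties:
\begin{itemize}
\item Type $k$ implies type $k-2$.
\item If $V_t$ has type $k+1$, then $V_{t+q_{k+1}}$ has type $k$ and $V_t=g_k(V_{t+q_{k+1}})$.
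\end{itemize}

Let $d_k(z)$ be the hyperbolic distance from $z$ to $B\cup H_{1/2}(J_k)$.

\begin{prop}\label{prop:nest}
There is $D$ such that $d_k(z)\le D$ for all large $k$ and all points $z$ of type $k$.
\end{prop}

\begin{proof}
\emph{Step 1. A bound for each $k$.} We claim that there is $\kappa_k>0$ with
\begin{equation}\label{eq:fixed}
\omega(z,J_k)\ge\kappa_k\quad\text{for all $z$ of type $k$.}
\end{equation}
By \eqref{eq:R}, the harmonic measure of $(0,1)$ is bounded below on $R$. Apply the branches of the word one at a time, keeping the real part of the interval. A step that does not cut preserves the lower bound, by Lemma \ref{lem:loewner}(1). At a cut, one of the two parts carries half of the harmonic measure. If it is the real part, the same lemma applies. Otherwise Lemma \ref{lem:raise} puts the image in a bounded part of a cone at an endpoint of the new interval. This proves \eqref{eq:fixed}.

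\smallskip
\emph{Step 2. Bounded loss.} We claim that
\begin{equation}\label{eq:loss}
d_{k+1}(g_k(\zeta))\le d_k(\zeta)+C\quad\text{for all }\zeta\in\BH .
\end{equation}
By the Schwarz lemma, it suffices to consider $\zeta\in B\cup H_{1/2}(J_k)$.

The set $g_k(B)$ is a lift of $B_{q_{k+1}}$. It lies in the cone \eqref{eq:cone} at an endpoint of $J_{k+1}$. Its points of height at most $|J_{k+1}|$ are at bounded distance from $H_{1/2}(J_{k+1})$. Its other points are at bounded distance from $B$.

The point $c_{q_{k+1}}$ divides $J_k$ into two intervals. The map $g_k$ sends one of them onto $J_{k+1}$, and its last factor raises the other into $\partial B$. A point of $H_{1/2}(J_k)$ has harmonic measure at least $1/4$ on one of the two. So Lemmas \ref{lem:loewner}(1) and \ref{lem:raise} give \eqref{eq:loss}.

\smallskip
\emph{Step 3. Contraction.} Fix a large $k_0$ and let $k>k_0$. We claim that there are $\lambda<1$ and $C$, independent of $k$, such that
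\begin{equation}\label{eq:contract}
d_{k+1}(g_k(z))\le\lambda\,d_k(z)+C\quad\text{for all $z$ of type $k$.}
\end{equation}
By \eqref{eq:loss}, this holds whenever $d_k(z)$ is bounded. By symmetry assume $J_k=(0,b)$ with $b>0$, and write $z=x+iy$. If $x\le b+y$, then $d_k(z)$ is bounded, by \eqref{eq:R}. So assume $x>b+y$.

Let $k_1\in\{k_0,k_0+1\}$ have the parity of $k$. If $x\ge c_{q_{k_1-1}}$, then \eqref{eq:fixed} for $k_1$ bounds $y$ below, and again $d_k(z)$ is bounded. Otherwise
\[
x\in Y=[c_{q_{j+1}},c_{q_{j-1}}]\quad\text{for some }k_1\le j\le k,\quad j\equiv k\pmod 2 .
\]
The points $c_{q_{j-1}+mq_j}$ divide $Y$ into $a_{j+1}$ \emph{tiles} of level $j$. These points are consecutive closest approaches from the right, at times at most $q_{k+1}$. Hence $g_k$ raises every tile. By Lemmas \ref{lem:limit} and \ref{lem:real}, both endpoints of $Y$ are $\asymp x$, and the leftmost and rightmost tiles have length $\asymp x$.

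Suppose first that $x$ lies in the closure of one of these two tiles. Put $\hat z=x+i(x-b)$, so that $d_k(\hat z)$ is bounded. The tile has definite harmonic measure at every point of the segment $[z,\hat z]$. By Lemma \ref{lem:raise}, $\|Dg_k\|\le\lambda$ on the segment. The set $B\cup H_{1/2}(J_k)$ lies in $\{\re\zeta\le b+K'\im\zeta\}$, so the hyperbolic length $\log((x-b)/y)$ of the segment is at most $d_k(z)+C$. Together with \eqref{eq:loss} at $\hat z$, this gives \eqref{eq:contract}.

Suppose now that $x$ lies in another tile. We show that $y\gtrsim x$, so that $d_k(z)$ is bounded. Since $z$ has type $j$, we have $z=g_{j-1}(z')$ with $z'$ of type $j-1$. In particular $z'\in R-1$, so $\re z'\le K'\im z'$.

The map $g=g_{j-1}$ extends by reflection to a univalent map on $\C\setminus(\R\setminus T_{j-1})$, and it moves tiles one place to the right. Let $\Xi$ be $Y$ with its rightmost tile removed. Then $x=g(\xi)$ for some $\xi\in\Xi$. The interval $\Xi$ has length $\lesssim x$, and it is at distance $\gtrsim x$ from $0$ and from the ends of $T_{j-1}$. Its image contains the rightmost tile. So Koebe's theorem gives $|g'(\xi)|\gtrsim1$.

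A disk about $\xi$ of radius $\asymp x$ lies in the domain of $g$ and does not contain $z'$. By injectivity and the one-quarter theorem, a disk about $x$ of radius $\asymp x$ does not contain $z$. Thus $y\gtrsim x$, and \eqref{eq:contract} is proved.

\smallskip
Let $D_k$ be the supremum of $d_k$ over points of type $k$. It is finite by Step 1, and $D_{k+1}\le\lambda D_k+C$ by Step 3. So the sequence $D_k$ is bounded.
\end{proof}

\subsection{First entry to the nest}

\begin{proof}[Proof of the Main Lemma in case \textup{(b)}]
Given $\varepsilon>0$, we fix a large $k$, as specified below, and then let $N\to\infty$.

Every point of $\Gamma$ enters a fixed compact subarc of $J_k$ within a bounded time. Points of $R$ close enough to that subarc have the word of $J_k$. So there is $\eta'=\eta'(k)>0$ with the following property for large $N$: if $P^{\lfloor N/2\rfloor}(V)$ comes within $\eta'$ of $\Gamma$, then some $V_t$ has type $k$. If it does not come that close, then $V_{\lfloor N/2\rfloor}$ has bounded hyperbolic diameter, and $\diam V<\varepsilon$ for large $N$ by Lemma \ref{lem:small}(1).

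We may therefore let $t$ be the first time at which $V_t$ has type $j\in\{k,k+1\}$. We claim that $F_{w_0}\circ\cdots\circ F_{w_{t-1}}$ does not cut the lift of $J_j$ in $(0,1)$. Suppose that the factor $F_{w_s}$ does. Then $c_{t-s}\in J_j$, so $t-s\ge q_{j+1}$. The real part of the image after this cut is an interval ending at a lift of $c$. Its points have the word $w_s\dots w_{t+n_j-1}$, whose length is at least $n_{j+1}\ge n_{k+1}$. This interval overlaps $J_k$ or $J_{k+1}$. So $V_s$ has type $k$ or $k+1$, contrary to the choice of $t$.

Now $V=\pi g(V_{t+q_j})$, where $g$ is a composition of $t+q_j$ branches whose first $q_j$ factors form $g_{j-1}$. Let $I'$ and $I''$ be the two intervals into which $c_{q_j}$ divides $J_{j-1}$. By Proposition \ref{prop:nest},
\[
V_{t+q_j}\subset N_{D+1}(B)\cup H_\kappa(I')\cup H_\kappa(I''),\qquad\kappa=\kappa(D).
\]
The map $g_{j-1}$ raises one of $I',I''$ and maps the other onto $J_j$. By the claim, $g$ cuts neither of them. By Lemma \ref{lem:small}(2) and (3), the images of the three sets under $\pi g$ have diameter less than $\varepsilon/3$, provided $k$ is large in terms of $\varepsilon$. Since $V$ is connected, $\diam V<\varepsilon$.
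\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

We use two classical results.

\begin{thm}[Ma\~n\'e \cite{Man93}; see also \cite{ST00}]\label{thm:mane}
Suppose $x\in J(f)$ is not a parabolic periodic point and is not in the limit set of a recurrent critical point. For every $\varepsilon>0$ there is a neighborhood $U$ of $x$ such that all components of $f^{-n}(U)$, $n\ge0$, have diameter at most $\varepsilon$. Their maximal diameter tends to $0$ as $n\to\infty$.
\end{thm}

A set has \emph{property S} if, for every $\varepsilon>0$, it is a finite union of connected sets of diameter less than $\varepsilon$.

\begin{thm}[{\cite[Chapter VI, \S4]{Why42}}]\label{thm:why}
A simply connected domain with property S has locally connected boundary. A continuum in $\EC$ is locally connected if its complementary components have locally connected boundaries and, for each $\varepsilon>0$, only finitely many of them have diameter greater than $\varepsilon$.
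\end{thm}

Let $f$ be as in the Main Theorem. Let $\MS$ be the union of the closed disks of those tame cycles that have a recurrent critical point on their boundary. These disks are Jordan domains. Their closures are disjoint: by minimality, two boundaries that meet would coincide, and an iterate of $f$ would then have degree one. Let $\Lambda$ be the union of $\partial\MS$ and the parabolic cycles. Theorem \ref{thm:mane} applies at every point of $J(f)\setminus\Lambda$.

There is no other rotation domain. Indeed, $J(f)$ is connected, so it would be a Siegel disk. Arcs of its invariant curves do not shrink under pullback, so its boundary would lie in $\Lambda$. That boundary would then be one of the curves of $\partial\MS$, and again an iterate would have degree one.

Let $\MT$ be a union of Jordan domains, consisting of a neighborhood of each attracting periodic point and an attracting petal in each periodic parabolic component. Let $\MT^*$ be $\overline\MT$ with the parabolic points removed. We choose $\MT$ so that $\MT^*$ lies in the Fatou set, $f(\MT^*)\subset\MT$, and every orbit in an attracting or parabolic basin enters $\MT$.

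\subsection{Shrinking of admissible sets}

A connected set $V$ is \emph{$n$-admissible} if $f^n(V)$ misses $\MT\cup\MS$. Its earlier images then miss $\MT\cup\MS$ as well.

\begin{prop}\label{prop:shrink}
There are $\delta_0>0$ and $\varepsilon_n\to0$ such that every $n$-admissible set $V$ with $\diam f^n(V)\le\delta_0$ satisfies $\diam V\le\varepsilon_n$.
\end{prop}

\begin{proof}
Write $V^t=f^t(V)$. In Steps 1 and 2, $o(1)$ is uniform as $N\to\infty$.

\smallskip
\emph{Step 1.} There is $\eta>0$ such that $\diam V=o(1)$ whenever $V$ is $N$-admissible and every $V^t$, $t\le N$, has diameter at most $\eta$ and lies within $\eta$ of $\Lambda$.

For small $\eta$, the sets $V^t$ follow one cycle of components of $\Lambda$. For a Siegel cycle, apply the Main Lemma to the return map of the distinguished disk, and use continuity. For a parabolic cycle, an orbit that stays near it forever and avoids $\MT$ is the cycle itself, by the flower theorem. By compactness, $V$ lies within $o(1)$ of the cycle.

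\smallskip
\emph{Step 2.} There is $\delta>0$ such that $\diam V=o(1)$ whenever $V$ is $3N$-admissible and $\diam V^t\le\delta$ for all $t\le3N$.

Put $E=\{x\in J(f):\dist(x,\Lambda)\ge\eta/2\}$. By Theorem \ref{thm:mane} and compactness, choose $\delta<\eta$ so that the pullbacks of the disks of radius $2\delta$ centered in $E$ shrink uniformly. Every Fatou orbit enters the interior of $\MT\cup\MS$. So $V^t$ lies within $o(1)$ of $J(f)$ for $t\le2N$.

Let $t\le2N$ be the last time at which $V^t$ is not within $\eta$ of $\Lambda$. If there is no such time, Step 1 applies. Otherwise $V^t$ has a point within $o(1)$ of $E$. If $t\ge N$, the choice of $\delta$ gives the claim. If $t<N$, then $\diam V^{t+1}=o(1)$ by Step 1. So $V^t$ lies in a disk of radius $o(1)$ centered in $E$, and Theorem \ref{thm:mane} gives $\diam V=o(1)$.

\smallskip
\emph{Step 3.} Choose $\delta'\le\delta$ so that a connected set whose image has diameter at most $\delta'$ has diameter at most $\delta$. Choose $N$ so that the bound in Step 2 is at most $\delta'$. By continuity, choose $\delta_0$ so that $\diam V^n\le\delta_0$ implies $\diam V^t\le\delta'$ for $n-3N\le t\le n$.

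Let $t<n-3N$, and suppose $V^{t+1},\dots,V^n$ have diameter at most $\delta'$. Then $\diam V^t\le\delta$, and Step 2 improves this to $\delta'$. By descending induction, all $V^t$ have diameter at most $\delta'$. Now apply Step 2 with $\lfloor n/3\rfloor$ in place of $N$.
\end{proof}

\subsection{Boundaries of attracting and parabolic basins}

Call a set \emph{finely divisible} if it is a finite union of arbitrarily small path-connected sets. This property passes to preimages under $f$, by path lifting and continuity. Jordan domains and the set $\MT^*$ are finely divisible.

\begin{prop}\label{prop:basin}
The union $A$ of the periodic attracting and parabolic components is finely divisible.
\end{prop}

\begin{proof}
The sets $A_n=A\cap f^{-n}(\MT^*)$ are finely divisible, and they increase to $A$. So there is $M$ such that each point of $A_1\setminus A_0$ is joined to $\MT^*$ by a path in $A$ made of at most $M$ subpaths of diameter at most $\delta_0$. We stop each such path when it first meets $\MT^*$, so that it avoids $\MT$.

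Lifting by $f^j$, we join each point of $A_{j+1}\setminus A_j$ to a point of $A_j\setminus A_{j-1}$, for $j\ge1$. Call such a lift a \emph{step of order $j$}. It is $j$-admissible, and its diameter is at most $M\varepsilon_j$ by Proposition \ref{prop:shrink}. An \emph{$(n,m)$-path} is a concatenation of steps of orders $n-1,\dots,m$. It is $m$-admissible, and for $m\ge2$ its image is an $(n-1,m-1)$-path.

Choose $N$ with $\varepsilon_N\le\delta_0/2$. Then choose $m_0\ge1$ with $M\varepsilon_j\le\delta_0/(2N)$ for all $j\ge m_0$. We claim that every $(n,m_0)$-path has diameter at most $\delta_0$. Its last $N$ steps have total diameter at most $\delta_0/2$. The remaining part, if any, is mapped by $f^N$ to an $(n-N,m_0)$-path. By induction on $n$ and Proposition \ref{prop:shrink}, that part has diameter at most $\delta_0/2$. This proves the claim.

It follows that every $(n,m)$-path with $m\ge m_0$ has diameter at most $\varepsilon_{m-m_0}$. Take $m$ large and divide $A_m$ into finitely many small path-connected sets. Add to each of them all $(n,m)$-paths ending in it. The resulting sets are small and path-connected, and their union is $A$.
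\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of the Main Theorem]
All Fatou components are simply connected and eventually periodic. The periodic ones are finely divisible, by Proposition \ref{prop:basin} or because they are Jordan domains. So every Fatou component has property S, and hence has locally connected boundary.

There are finitely many non-periodic components $U'$ whose image is periodic. They miss $\MT\cup\MS$, and each is a union of at most $M$ path-connected sets of diameter at most $\delta_0$. Every non-periodic component $U$ is mapped onto some $U'$ by an iterate $f^n$. The components $U,f(U),\dots,f^n(U)$ are distinct, so each critical point lies in at most one of them. Hence the degree of $f^n:U\to U'$ is at most a constant $M'$.

Thus $U$ is a union of at most $MM'$ sets to which Proposition \ref{prop:shrink} applies, and $\diam U\le MM'\varepsilon_n$. Each $n$ corresponds to finitely many $U$. By Theorem \ref{thm:why}, $J(f)$ is locally connected.
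\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quad}]
Suppose $P_\theta$ has a Siegel disk bounded by a Jordan curve through the critical point. Then $J(P_\theta)$ is connected and (b) holds, so the Main Theorem applies.

Conversely, suppose $J(P_\theta)$ is locally connected. By the theorem of Douady and Sullivan \cite[\S18]{Mil06}, the origin is not a Cremer point, and the boundary of its Siegel disk contains the critical point. This boundary is a Jordan curve, as is the boundary of every bounded Fatou component of a polynomial with locally connected Julia set.

Finally, by \cite{Che17,SY16} there is $N_0$ with the following property. If all $a_n\ge N_0$, then $P_\theta$ has a Siegel disk bounded by a Jordan curve through the critical point exactly when $\theta$ is a Herman number.
\end{proof}

\end{document}
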